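# A Regularized Newton Method with Extrapolation Steps for Holomorphic Fixed-Point Problems and Horn's Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how fast a fixed point can be computed when the mapping is holomorphic. We rely on two observations: i) the zeros of the regularized fixed-point residual form a path that is analytic and bounded in a fixed sector; ii) extrapolation of logarithmic order predicts this path well enough to enter the exponentially small region where Newton's method is known to converge. The resulting method finds an $\varepsilon$-approximate fixed point of any holomorphic self-map of the unit ball of any complex norm in $O(\log^2(1/\varepsilon))$ Newton steps. Its bit complexity is polynomial. As the main application, we solve the constructive form of Horn's problem in randomized polynomial time: whenever Hermitian matrices with given spectra and sum zero exist, we construct them in time polynomial in the input length and $\log(1/\varepsilon)$. We also compute all spectral bands of a universal covering tree in deterministic polynomial time.

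## 1. Introduction

We consider the fixed-point problem
$$
\text{find } z\in\Omega \text{ such that } \|z-T(z)\|\le\varepsilon, \tag{1.1}
$$
where $\Omega\subset\mathbb C^d$ is bounded, open and convex, $\|\cdot\|$ is an arbitrary norm, and $T:\Omega\to\overline\Omega$ is holomorphic. Many real problems take this form, because mappings built from sums, congruences and inverses of positive definite matrices extend to holomorphic self-maps. Our main example is the constructive form of Horn's problem [Ho]:

**(H)** *Given nonincreasing vectors $\alpha^1,\dots,\alpha^s\in\mathbb Q^n$ that are the spectra of some Hermitian matrices with sum zero, find Hermitian matrices with sum zero whose eigenvalues are within $\varepsilon$ of these vectors.*

The feasible spectra were characterized by Klyachko [Kl] and Knutson and Tao [KT], and feasibility is decidable in polynomial time [MNS]. These results do not produce the matrices. Franks [Fr] constructs them by a first-order scaling method in time polynomial in $1/\varepsilon$. The averaged iteration of [HRS] for the matrix Dyson equation has a similar drawback: it slows down as the spectral parameter approaches the real axis.

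Faster methods are known for several classes. Geodesic second-order methods [AGLOW, BFGOWW] depend logarithmically on $1/\varepsilon$, but they need a bound on the size of the scaling. For (H), the reduction to operator scaling [GGOW, Fr] is polynomial in the common denominator of the data, which can be exponential in the input length. To the best of our knowledge, it has remained open whether (H) can be solved in time polynomial in the input length and $\log(1/\varepsilon)$. Newton's method runs in polynomial time on probabilistic polynomial systems [ESY], where the analysis uses order and convexity. For nonexpansive mappings, polynomial-time algorithms are known in $\ell_2$ [STW], in $\ell_p$ for even $p$ [DFZ], and in $\ell_\infty$, by a result of OpenAI presented in [Fe]. The case of an arbitrary norm is open [ACPSY, HLSW].

Our starting point is the approach of Xiao, Li, Wen and Zhang [XLWZ]. They view a first-order method as a fixed-point mapping $T$ and apply Newton's method to the residual $F=I-T$, with regularized matrix $F'+\mu I$. Monotonicity makes this matrix invertible, and a projection step ensures global convergence. In our setting $F$ need not be monotone, but a Cauchy estimate bounds $(F'+\mu I)^{-1}$ along the path $F(z)+\mu z=0$. This bound only gives a Newton region of radius $\mu^{O(1)}$, so ordinary continuation would need exponentially many steps. We therefore replace the projection step by an extrapolation step of order $O(\log(1/\varepsilon))$.

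Our contributions are the following.

1. If $\Omega$ is the unit ball of any complex norm, then (1.1) is solved in $O(\log^2(1/\varepsilon))$ Newton steps, independently of the dimension. It is also solved in polynomial time from values of $T$ alone. For other convex domains, the step count is multiplied by the ratio of the outer and inner radii, up to logarithms (Theorems 3.5 and 3.6).
2. Problem (H) is solved in randomized polynomial time, with real symmetric output (Theorem 4.1).
3. The spectrum of a self-adjoint linear pencil in free unitaries or free semicircular variables is computed in deterministic polynomial time (Theorem 4.6).

The first result answers the question on arbitrary norms for holomorphic mappings only. We do not settle it for nonsmooth mappings.

Several ingredients are classical. Holomorphic resolvent paths are studied in [RS], high-order predictors in [AG], and high-precision analytic continuation in [vdH]. Newton continuation is applied to scalar equations of free probability in [CDK]. The use of random flags for (H) comes from [Fr], following [Kl]. The mapping we iterate for (H) is a version of Tyler's iteration [Ty]. What we add is the complexity analysis of Section 3, the bound for random flags in Lemma 4.4, and their consequences.

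Section 2 describes the mappings we treat. Section 3 presents the method and its convergence. Section 4 contains the applications, and Section 5 concludes.

### 1.1. Notations

We write $B(z,r)$ for the open ball of $\|\cdot\|$, and $[k]=\{1,\dots,k\}$. Matrices and linear mappings carry operator norms. The orthogonal projector onto a subspace $E$ is $P_E$. For a square matrix, $\operatorname{Re}Y=(Y+Y^*)/2$. We use Cauchy's estimate in the following form: if $f$ is holomorphic and bounded by $M$ on $B(z,r)$, then $\|f'(z)\|\le M/r$. Matrix inputs have rational real and imaginary parts, written in binary.

## 2. Holomorphic self-maps and fixed-point algorithms

### 2.1. Nonexpansive mappings

Let $K$ be a convex set with $0\in K\subset B(0,R)$, possibly contained in $\mathbb R^d$. Suppose that $T:K\to K$ extends to a holomorphic nonexpansive mapping on $\Omega=K+B(0,r)$. Then $T(\Omega)\subset\Omega$ and $B(0,r)\subset\Omega\subset B(0,R+r)$. Hence (1.1) covers such mappings in every norm.

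### 2.2. Self-maps of the matrix half-plane

Let $\mathcal H=\{Y\in\mathbb C^{n\times n}:\operatorname{Re}Y\succ0\}$. The property $\operatorname{Re}Y\succ0$ is preserved by sums, by inversion, and by $Y\mapsto V^*YV$ when $V$ has full column rank. If $\operatorname{Re}Y\succeq tI$ with $t>0$, then $\|Y^{-1}\|\le1/t$. The Cayley transform
$$
C(Y)=(I-Y)(I+Y)^{-1}=2(I+Y)^{-1}-I
$$
is an involution that exchanges $\mathcal H$ with the open unit ball of the operator norm. Every holomorphic $\Psi:\mathcal H\to\mathcal H$ therefore gives a self-map $T=C\circ\Psi\circ C$ of that ball.

### 2.3. Convergence of the fixed-point algorithms

**Lemma 2.1** (Earle and Hamilton [EH]). *Let $\Omega$ be a bounded domain and let $\Phi:\Omega\to\Omega$ be holomorphic, with image at positive distance from $\partial\Omega$. Then $\Phi$ has a unique fixed point, and its iterates converge to that point from every start.*

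Suppose that $\Phi$ also depends holomorphically on a parameter and satisfies the hypothesis for each parameter value. Then the fixed point is a pointwise limit of uniformly bounded holomorphic functions of the parameter. It is therefore holomorphic, by Vitali's theorem.

Applied to $T/(1+\mu)$ with $\mu$ of order $\varepsilon$, Lemma 2.1 gives a convergent method for (1.1). Its guaranteed contraction factor is only $1-O(\varepsilon)$.

## 3. Newton method for holomorphic fixed-point equations

Let $F=I-T$ and $F_\mu(z)=F(z)+\mu z$. After translating and scaling, we may make the following assumption. For the unit ball it holds with $\kappa=1$.

**Assumption 3.1.** *The set $\Omega$ is open and convex, $B(0,1)\subset\Omega\subset B(0,\kappa)$ for a known integer $\kappa\ge1$, and $T:\Omega\to\overline\Omega$ is holomorphic.*

### 3.1. Analyticity of the regularized path

**Lemma 3.2.** *Let Assumption 3.1 hold.*

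(i) *For every $\mu$ in the sector $\kappa|\operatorname{Im}\mu|<\operatorname{Re}\mu$, the mapping $F_\mu$ has a unique zero $z(\mu)\in\Omega$. This zero is holomorphic in $\mu$.*

(ii) *For real $\mu>0$, we have $\|z(\mu)\|\le\kappa/(1+\mu)$, $\|F(z(\mu))\|\le\kappa\mu$ and $B(z(\mu),\mu/(1+\mu))\subset\Omega$.*

(iii) *For real $\mu>0$, we have $\|F_\mu'(z(\mu))^{-1}\|\le\kappa/\mu$.*

*Proof.* Let $g$ be the gauge of $\Omega$. It is sublinear and satisfies $g(w)\le\|w\|$. The zeros of $F_\mu$ are the fixed points of $\lambda T$, where $\lambda=1/(1+\mu)$.

(i) Write $\mu=\mu_1+i\mu_2$. For $w\in\overline\Omega$,
$$
g(\lambda w)\le\operatorname{Re}\lambda+\kappa|\operatorname{Im}\lambda|
=\frac{1+\mu_1+\kappa|\mu_2|}{|1+\mu|^2}
\le\frac{1+2\mu_1}{(1+\mu_1)^2}<1.
$$
Hence Lemma 2.1 and the remark after it apply to $\lambda T$.

(ii) These claims follow from $z(\mu)=\lambda T(z(\mu))$, $F(z(\mu))=-\mu z(\mu)$ and $g(z(\mu))\le\lambda$.

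(iii) For $\|c\|<1$, the mapping $\lambda T+(1-\lambda)c$ has gauge at most $\lambda+(1-\lambda)\|c\|<1$. Its fixed point $y(c)$ is holomorphic in $c$, is bounded by $\kappa$, and satisfies $F_\mu(y(c))=\mu c$. Differentiating at $c=0$ gives $F_\mu'(z(\mu))\,y'(0)=\mu I$. Cauchy's estimate gives $\|y'(0)\|\le\kappa$. ∎

### 3.2. A regularized Newton method with extrapolation steps

Fix a target $\underline\mu\in(0,1/2]$ and set
$$
M=\frac{2\kappa}{\underline\mu},\qquad m=\lceil\log_2(4M^3)\rceil,\qquad
\rho=1-\frac1{32\kappa m},\qquad \mu_k=\kappa\,16^m\rho^k\quad(k\in\mathbb Z).
$$
At iteration $k$, we extrapolate the last $m$ iterates:
$$
u^k=\sum_{j=1}^m(-1)^{j+1}\binom mj z^{k-j}. \tag{3.1}
$$
We then solve one regularized Newton system, to the accuracy
$$
\big\|(F'(u^k)+\mu_kI)v^k+F(u^k)+\mu_ku^k\big\|\le\tau:=\frac{16^{-m}}{4M}. \tag{3.2}
$$

> **Algorithm 1: A regularized Newton method with extrapolation steps**
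>
> 1. Set $z^0=z^{-1}=\dots=z^{1-m}=0$ and $k=1$.
> 2. While $\mu_k\ge\underline\mu$:
>    - compute $u^k$ by (3.1);
>    - compute $v^k$ satisfying (3.2);
>    - set $z^k=u^k+v^k$ and increase $k$ by one.
> 3. Return the last iterate $z^K$ and its parameter $\mu_K$.

### 3.3. Fast local convergence

**Lemma 3.3.** *Let $\mu\ge\underline\mu$ and $\|u-z(\mu)\|\le1/(16M^4)$. Then $u\in\Omega$ and $\|F_\mu'(u)^{-1}\|\le2M$. If $\|F'_\mu(u)v+F_\mu(u)\|\le\tau$, then*
$$
\|u+v-z(\mu)\|\le8M^4\|u-z(\mu)\|^2+2M\tau .
$$

*Proof.* Write $z=z(\mu)$. By Lemma 3.2, $T$ is holomorphic and bounded by $M$ on $B(z,1/M)$, and $\|F_\mu'(z)^{-1}\|\le M$. Applying Cauchy's estimate twice gives
$$
\|T'\|\le2M^2\ \text{ on } B(z,1/(2M)),\qquad \|T''\|\le8M^3\ \text{ on } B(z,1/(4M)). \tag{3.3}
$$
Thus $\|F_\mu'(u)-F_\mu'(z)\|\le1/(2M)$, which proves the bound on the inverse. Moreover,
$$
F_\mu'(u)(u+v-z)=\big[F_\mu'(u)v+F_\mu(u)\big]+\big[F_\mu(z)-F_\mu(u)-F'_\mu(u)(z-u)\big].
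$$
The first bracket has norm at most $\tau$, and the second has norm at most $4M^3\|u-z\|^2$. ∎

### 3.4. Global convergence

The next lemma shows that the extrapolation error is exponentially small in $m$, although the relative step $1-\rho$ is only polynomially small.

**Lemma 3.4.** *For every integer $k$,*
$$
\Big\|\sum_{j=0}^m(-1)^j\binom mj z(\mu_{k-j})\Big\|\le\kappa\,8^{-m}.
$$

*Proof.* By Lemma 3.2(i), $\zeta(\sigma)=z(e^{-\sigma})$ is holomorphic and bounded by $\kappa$ on the strip $|\operatorname{Im}\sigma|<1/(2\kappa)$. Hence $\|\zeta^{(m)}\|\le\kappa\,m!\,(2\kappa)^m$ on the real line.

The sum is an $m$-th backward difference of $\zeta$ with step $h=\log(1/\rho)\le1/(16\kappa m)$. Such a difference is an integral of $\zeta^{(m)}$ over a cube $[0,h]^m$. Its norm is therefore at most $\kappa(2\kappa mh)^m\le\kappa\,8^{-m}$. ∎

**Theorem 3.5.** *Let Assumption 3.1 hold. Algorithm 1 is well defined and stops after $K=O(\kappa\log^2(\kappa/\underline\mu))$ iterations. Its output satisfies $\underline\mu\le\mu_K<2\underline\mu$, $z^K\in\Omega$, and*
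$$
\|z^K-z(\mu_K)\|\le16^{-m}\le M^{-12},\qquad \|F(z^K)\|\le3\kappa\underline\mu .
$$
*In particular, the choice $\underline\mu=\varepsilon/(3\kappa)$ solves (1.1).*

*Proof.* We show by induction that $\|z^k-z(\mu_k)\|\le16^{-m}$. For $k\le0$, this follows from Lemma 3.2(ii), since $\mu_k\ge\kappa16^m$.

Suppose that it holds for all indices below $k$. By (3.1) and Lemma 3.4,
$$
\|u^k-z(\mu_k)\|\le2^m16^{-m}+\kappa\,8^{-m}\le M8^{-m}.
$$
Since $2^m\ge4M^3$, the right side is at most $1/(16M^4)$. Lemma 3.3 then gives
$$
\|z^k-z(\mu_k)\|\le8M^6\,64^{-m}+\tfrac12\,16^{-m}\le16^{-m},
$$
which completes the induction.

The bound on $K$ follows from $\log(1/\rho)\ge1/(32\kappa m)$ and $\log(\mu_0/\underline\mu)=O(m)$. The bounds on $\mu_K$ follow from the stopping rule. Finally, Lemma 3.2(ii) and (3.3) give $z^K\in\Omega$ and
$$
\|F(z^K)\|\le2\kappa\underline\mu+(1+2M^2)M^{-12}\le3\kappa\underline\mu. \qquad ∎
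$$

### 3.5. A derivative-free implementation

**Theorem 3.6.** *Let Assumption 3.1 hold, and let $2^{-\beta}\|z\|_2\le\|z\|\le2^\beta\|z\|_2$ for a known $\beta\ge 0$. Suppose that $T$ can be evaluated at rational points of $\Omega$ to any number of bits in polynomial time. Then Algorithm 1 can be run deterministically in time polynomial in $d$, $\kappa$, $\beta$ and $\log(1/\underline\mu)$. It uses $d+1$ values of $T$ per iteration and never evaluates the norm.*

*Proof.* Let $\ell$ be a large constant multiple of $m+\beta+\log d$, and write $\Lambda=2^\beta dM$. Evaluate $T$ to accuracy $4^{-\ell}$ at $u^k$ and at the points $u^k+2^{-\ell}e_j$, $j\in[d]$. These points lie in $B(z(\mu_k),1/(4M))$.

By (3.3), the matrix of forward differences is within $2^{-\ell}\Lambda^{O(1)}$ of $T'(u^k)$. By Lemma 3.3, the corresponding approximation of $F_{\mu_k}'(u^k)$ has an inverse of norm at most $4M$.

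Solve the approximate Newton system in exact rational arithmetic, and round $z^k$ to $\ell$ bits after the binary point. Since $\mu_k\le M^{O(1)}$, the left side of (3.2) is at most $2^{-\ell}\Lambda^{O(1)}\le\tau$. All numbers have polynomial length. ∎

Both applications use the following form of this result.

**Corollary 3.7.** *Let $\Psi:\mathcal H\to\mathcal H$ be holomorphic and exactly computable at rational points in polynomial time. Given $\xi\in(0,1/2]$, one can compute, in time polynomial in $n$ and $\log(1/\xi)$, a number $\eta\in[\xi/3,\xi]$ and a matrix $\tilde S$ with $\|\tilde S-S\|\le\xi^3$. Here $S$ is the unique solution in $\mathcal H$ of*
$$
S=(\Psi(S)+\eta I)(I+\eta\Psi(S))^{-1}. \tag{3.4}
$$

*Proof.* Apply Theorems 3.5 and 3.6 to $T=C\circ\Psi\circ C$ with $\kappa=1$ and $\underline\mu=\xi$, so that $M=2/\xi$. Put $\mu=\mu_K$ and $\eta=\mu/(2+\mu)$.

Under the substitution $S=C(z)$, the equation $z=T(z)/(1+\mu)$ becomes (3.4). We have $\|(I+z(\mu))^{-1}\|\le M$ and $\|(I+z^K)^{-1}\|\le2M$. Hence $\tilde S=C(z^K)$ satisfies $\|\tilde S-S\|\le4M^2M^{-12}\le\xi^3$. ∎

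## 4. Applications

### 4.1. Applications to Horn's problem

**Theorem 4.1.** *Let $\alpha^1,\dots,\alpha^s\in\mathbb Q^n$, $s\ge2$, be nonincreasing vectors that are the spectra of Hermitian matrices with sum zero. Let $\varepsilon\in(0,1]$. There is a randomized algorithm whose running time is polynomial in the input length and $\log(1/\varepsilon)$, and which succeeds with probability at least $1/2$. On success, it returns rational symmetric matrices $A_1,\dots,A_s$ with $\sum_iA_i=0$ such that the $k$-th largest eigenvalue of $A_i$ is within $\varepsilon$ of $\alpha^i_k$ for all $i,k$.*

#### 4.1.1. The fixed-point mapping

Choose an integer $c>\max_{i,k}|\alpha^i_k|$ and put
$$
\lambda^i_k=\frac{\alpha^i_k+c}{sc},\qquad \lambda^i_{n+1}=0,\qquad p_{ik}=\lambda^i_k-\lambda^i_{k+1}\ge0 .
$$
By hypothesis, there are Hermitian matrices with spectra $\lambda^i$ and sum $I$. Note that $\sum_{i,k}\lambda^i_k=n$, $\sum_i\lambda^i_1\le2$ and $p_{in}>0$.

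Let $Z=(Z_1,\dots,Z_s)$ be a tuple of invertible real $n\times n$ matrices, and let $V_{ik}$ consist of the first $k$ columns of $Z_i$. Define
$$
\Phi_i(S)=\sum_{k=1}^np_{ik}\,V_{ik}\big(V_{ik}^TS^{-1}V_{ik}\big)^{-1}V_{ik}^T,\qquad \Phi=\sum_{i=1}^s\Phi_i .
$$
For $S\in\mathcal H$, every term has positive semidefinite real part, and the terms with $k=n$ equal $p_{in}S$. Hence $\Phi$ is a holomorphic self-map of $\mathcal H$. On positive definite matrices, it is order preserving and homogeneous of degree one.

For real $S\succ0$, take a QR factorization $S^{-1/2}Z_i=Q_iR_i$. The matrix
$$
H_i(S):=S^{-1/2}\Phi_i(S)S^{-1/2}=Q_i\operatorname{diag}(\lambda^i)Q_i^T \tag{4.1}
$$
has spectrum exactly $\lambda^i$. It therefore suffices to make $\sum_iH_i(S)$ close to $I$. We will show that, for random $Z$, the solution of (3.4) achieves this with $\log(1/\eta)$ of polynomial size.

#### 4.1.2. Random flags

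A *pattern* $\pi$ consists of an integer $q\in[n]$ and subsets $I_1,\dots,I_s\subset[n]$. It is *violating* if
$$
\sum_{i=1}^s\sum_{k\in I_i}\lambda^i_k>q .
$$
Let $Y_\pi$ be the set of tuples $(GW_1R_1,\dots,GW_sR_s)$ of complex $n\times n$ matrices with the following form. The matrix $G$ is arbitrary, each $R_i$ is upper triangular, and the columns of $W_i$ indexed by $I_i$ vanish below row $q$. Put
$$
L=sn^2,\qquad D=n2^{sn}3^L+sn .
$$

**Lemma 4.2.** *There is a nonzero polynomial $P$ on $\mathbb C^L$, of degree at most $D$, that vanishes on $Y_\pi$ for every violating $\pi$ and on every tuple with a singular member.*

*Proof.* Fix a violating pattern $\pi$. Let $Z^0$ consist of ordered orthonormal eigenbases of Hermitian matrices with spectra $\lambda^i$ and sum $I$. For a complex tuple $Z$ near $Z^0$, let $\mathcal V_{ik}$ be the span of the first $k$ columns of $Z_i$. Then $H(Z)=\sum_{i,k}p_{ik}P_{\mathcal V_{ik}}$ tends to $I$ as $Z\to Z^0$.

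Suppose that such a $Z$ lies in $Y_\pi$. All factors $G,W_i,R_i$ are then invertible. Let $E$ be the span of the first $q$ columns of $G$. The columns of $Z_iR_i^{-1}$ indexed by $I_i$ lie in $E$, so $\dim(E\cap\mathcal V_{ik})\ge|I_i\cap[k]|$. Consequently,
$$
q\|H(Z)\|\ge\operatorname{tr}(P_EH(Z))\ge\sum_{i,k}p_{ik}|I_i\cap[k]|=\sum_i\sum_{k\in I_i}\lambda^i_k .
$$
This is impossible when $Z$ is close enough to $Z^0$. Thus $Y_\pi$ misses a nonempty open set.

The set $Y_\pi$ is the image of a polynomial mapping with $L$ cubic components. A Zariski dense image contains a Zariski open set, so these components are algebraically dependent. By Perron's theorem, algebraically dependent polynomials of degree at most $a$ and transcendence degree $r$ satisfy a nonzero polynomial relation of degree at most $a^r$ [BMS]. Hence $Y_\pi$ lies in a hypersurface of degree at most $3^L$.

There are at most $n2^{sn}$ patterns. Let $P$ be the product of these relations and of the determinants $\det Z_i$. ∎

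The polynomial $P$ is used only in the analysis. Let $J$ be the least power of two with $J\ge2L(D+1)^{L+1}$, and put $\gamma=1/(4DJ)$. Both $\log J$ and $\log(1/\gamma)$ are $O(L^2)$.

**Lemma 4.3.** *Draw the $L$ entries of $Z$ independently and uniformly from $\{1/J,2/J,\dots,1\}$. With probability at least $1/2$, we have $P(Z+U)\ne0$ for all $U\in\mathbb C^L$ with $\|U\|_1\le\gamma$.*

*Proof.* Fix a multi-index $a$, a coordinate $j$, and the values of the other coordinates. As a function of coordinate $j$, the derivative $\partial^aP$ is either identically zero or has at most $D$ roots. Each root is at distance less than $1/(2J)$ from at most one grid point. Hence, with probability at least $1-D/J$,
$$
|\partial_j\partial^aP(Z)|\le2DJ\,|\partial^aP(Z)| .
$$
There are at most $L(D+1)^L$ relevant pairs $(a,j)$, so all these inequalities hold with probability at least $1/2$.

On this event, $|\partial^aP(Z)|\le(2DJ)^{|a|}|P(Z)|$ for every $a$. In particular $P(Z)\ne0$, since $P$ is not the zero polynomial. For $\|U\|_1\le\gamma$, Taylor's formula gives
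$$
|P(Z+U)-P(Z)|\le\big(e^{2DJ\|U\|_1}-1\big)|P(Z)|<|P(Z)|. \qquad ∎
$$

#### 4.1.3. Accuracy of the regularized solution

Set
$$
\delta=\frac{\varepsilon}{10nsc},\qquad \theta=\frac\delta n,\qquad
\Gamma=\Big(\frac{sn^3}{\gamma\,\theta^n}\Big)^2,\qquad \xi=\frac{\delta}{2\Gamma^n}.
$$
Then $\log(1/\xi)$ is polynomial in the input length and $\log(1/\varepsilon)$.

**Lemma 4.4.** *Let $Z$ satisfy the conclusion of Lemma 4.3. Let $S$ solve (3.4) with $\Psi=\Phi$ and $0<\eta\le\xi$. Then $S$ is real symmetric, $S\succ\eta I$, and*
$$
(1-n\delta)S\preceq\Phi(S)\preceq(1+\delta)S .
$$

*Proof.* The mapping $\Phi$ commutes with transposition and with complex conjugation. By uniqueness, $S$ is real symmetric. By (3.4), its eigenvalues $x_1\ge\dots\ge x_n$ lie in $(\eta,1/\eta)$, and
$$
\sum_iH_i(S)=\psi(S),\qquad \psi(x)=\frac{1-\eta/x}{1-\eta x}.
$$
The function $\psi$ is increasing on $(\eta,1/\eta)$, and $\psi(1)=1$. By (4.1), $\sum_k\psi(x_k)=n$. It therefore suffices to prove $\psi(x_1)\le1+\delta$. Suppose that this fails.

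*Step 1: a large eigenvalue gap.* We have $1/(1-\eta x_1)>1+\delta$, so $x_1\ge\delta/(2\eta)\ge\Gamma^n$. The trace identity gives $x_n\le1$. Hence there is an index $q<n$ with
$$
x_q>1,\qquad x_q/x_{q+1}\ge\Gamma .
$$
Let $E$ be the span of the eigenvectors for $x_1,\dots,x_q$. Then
$$
\sum_i\operatorname{tr}(P_EH_i(S))=\sum_{k\le q}\psi(x_k)>q+\delta. \tag{4.2}
$$

*Step 2: a violating pattern.* Fix $i$. Let $f_1,\dots,f_n$ be the columns of $Q_i$, and put $a_k=P_Ef_k$. For $k=1,\dots,n$ in turn, place $k$ in $I_i$ if $a_k$ is at distance more than $\theta$ from the span of the vectors selected before it.

Let $E_k\subset E$ be the span of the selected vectors with index at most $k$. Every $a_l$ with $l\le k$ is within $\theta$ of $E_k$. Since the $f_l$ are orthonormal,
$$
\sum_{l\le k}\|a_l\|^2\le\sum_{l\le k}\|P_{E_k}f_l\|^2+n\theta^2\le|I_i\cap[k]|+n\theta^2 .
$$
Multiplying by $p_{ik}$ and summing over $k$ yields
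$$
\operatorname{tr}(P_EH_i(S))\le\sum_{k\in I_i}\lambda^i_k+n\theta^2\lambda^i_1 .
$$
Since $2n\theta^2\le\delta$, inequality (4.2) shows that $\pi=(q,I_1,\dots,I_s)$ is violating.

*Step 3: a nearby point of $Y_\pi$.* The matrix with columns $a_k$, $k\in I_i$, has singular values at most $1$. By construction their product is at least $\theta^n$. Thus $\|P_Ev\|\ge\theta^n\|v\|$ for every $v\in\operatorname{span}\{f_k:k\in I_i\}$.

Let $N_i$ be the image of this span under $S^{1/2}$. For $w=S^{1/2}v\in N_i$,
$$
\|P_{E^\perp}w\|\le x_{q+1}^{1/2}\|v\|,\qquad \|w\|\ge x_q^{1/2}\theta^n\|v\| .
$$
It follows that
$$
\|P_{E^\perp}P_{N_i}\|\le\Gamma^{-1/2}\theta^{-n}=\frac{\gamma}{sn^3}.
$$
Put $Z_i'=(I-P_{E^\perp}P_{N_i})Z_i$. Since $Z_iR_i^{-1}=S^{1/2}Q_i$, the columns of $Z_i'R_i^{-1}$ indexed by $I_i$ lie in $E$. Taking an invertible $G$ whose first $q$ columns span $E$ shows that $Z'\in Y_\pi$. Hence $P(Z')=0$.

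On the other hand, $\|Z_i\|\le n$, so each of the $sn^2$ entries of $Z'-Z$ has modulus at most $\gamma/(sn^2)$. Thus $\|Z'-Z\|_1\le\gamma$, which contradicts Lemma 4.3. ∎

*Proof of Theorem 4.1.* Draw $Z$ as in Lemma 4.3, and report failure if some $Z_i$ is singular. Otherwise apply Corollary 3.7 to $\Psi=\Phi$ with the value of $\xi$ above. Replace $\tilde S$ by its real symmetric part, which does not increase its distance from $S$.

Since $S\succ(\xi/3)I$ and $3\xi^2\le\delta$, we have $(1-\delta)S\preceq\tilde S\preceq(1+\delta)S$. With probability at least $1/2$, Lemma 4.4 applies. Monotonicity and homogeneity of $\Phi$ then give
$$
\frac{(1-\delta)(1-n\delta)}{1+\delta}\,\tilde S\preceq\Phi(\tilde S)\preceq\frac{(1+\delta)^2}{1-\delta}\,\tilde S .
$$
Hence $\|\sum_iH_i(\tilde S)-I\|\le5n\delta$. The matrices $\hat A_i=sc\,H_i(\tilde S)-cI$ have spectra exactly $\alpha^i$, and $\|\sum_i\hat A_i\|\le\varepsilon/2$.

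The matrix $\tilde S$ is rational and its condition number is $O(\xi^{-2})$. So $\tilde S^{-1/2}$ can be approximated to polynomially many bits in polynomial time. For $i<s$, compute a rational symmetric $A_i$ with $\|A_i-\hat A_i\|\le\varepsilon/(2s)$, and put $A_s=-\sum_{i<s}A_i$. Then $\|A_i-\hat A_i\|\le\varepsilon$ for all $i$. Weyl's inequality completes the proof. ∎

### 4.2. Applications to spectra of free operators

Let $A$ be Hermitian and let $\mathcal S$ be a completely positive mapping, given by Kraus matrices. The matrix Dyson equation is
$$
G^{-1}=wI-A-\mathcal S(G),\qquad iG\in\mathcal H,\qquad t:=\operatorname{Im}w>0. \tag{4.3}
$$
We use the following result of [HRS]. For every $B\in\mathcal H$, the mapping $\Psi(Y)=(B+\mathcal S(Y))^{-1}$ has a unique fixed point $W(B)\in\mathcal H$, and this point is the limit of its iterates. By Vitali's theorem, $W$ is holomorphic. The solution of (4.3) is $G=-iW(B)$ with $B=-i(wI-A)$.

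**Proposition 4.5.** *The solution of (4.3) can be computed to accuracy $\varepsilon$ in deterministic time polynomial in the input length and $\log(1/\varepsilon)$. In particular, the dependence on $1/t$ is polylogarithmic.*

*Proof.* Apply Corollary 3.7 to $\Psi$, and put $Y=\Psi(S)$. Since $\operatorname{Re}B=tI$, we have $\|Y\|\le1/t$. By (3.4),
$$
S-Y=\eta(I-Y^2)(I+\eta Y)^{-1},\qquad\text{so}\qquad \|S-Y\|\le\xi(1+t^{-2}).
$$
Let $B'=B+\mathcal S(S-Y)$, and choose $\xi$ so small that $\|B'-B\|<t/4$. Then $Y=(B'+\mathcal S(Y))^{-1}$, and uniqueness gives $Y=W(B')$.

The function $W$ is bounded by $2/t$ within distance $t/2$ of $B$. By Cauchy's estimate, it is $8t^{-2}$-Lipschitz within distance $t/4$. Therefore
$$
\|\tilde S-W(B)\|\le\xi^3+\xi(1+t^{-2})(1+8\|\mathcal S\|t^{-2}).
$$
A choice of $\xi$ with $\log(1/\xi)$ of polynomial size makes this at most $\varepsilon$. ∎

Now let $A_0,\dots,A_r$ be $n\times n$ matrices, with $A_0$ Hermitian, and consider either
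$$
X=A_0\otimes1+\sum_{j=1}^r(A_j\otimes u_j+A_j^*\otimes u_j^*)
\qquad\text{or}\qquad
X=A_0\otimes1+\sum_{j=1}^rA_j\otimes s_j. \tag{4.4}
$$
In the first case, the $u_j$ are the generators of the free group in its regular representation. In the second case, the $s_j$ are free standard semicircular variables and the $A_j$ are Hermitian.

The first class contains the Jacobi operator on the universal cover of any finite connected weighted graph [ABS]: put a spanning tree and the potential in $A_0$, and assign a generator to each remaining edge. The second class describes the spectra of general Gaussian random matrices [BBvH]. Lehner's formulas [Le] give the two extreme points of the spectrum. We are not aware of an earlier polynomial bound in $\log(1/\varepsilon)$ for the interior gaps.

**Theorem 4.6.** *The spectrum of an operator (4.4) is a union of $n$ closed intervals, which may overlap or reduce to points. All their endpoints can be computed to within $\varepsilon$ in deterministic time polynomial in the input length and $\log(1/\varepsilon)$.*

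*Proof.* Scale so that $\|X\|\le1$, and assume $\varepsilon\le1/3$. Let $\nu$ be the spectral measure of $X$ for the normalized trace. Its support is the spectrum. Put $N(x)=\nu((-\infty,x])$. We use two known facts.

- Outside the spectrum, $N(x)\in\frac1n\mathbb Z$. See [PV] for the first case of (4.4) and [HST] for the second.
- A scalar polynomial $f$ of degree $q$ in the generators satisfies $\|f\|\le(q+1)^{3/2}\|f\|_{L^2}$. This follows by summing the bounds $\|f_k\|\le(k+1)\|f_k\|_{L^2}$ for its homogeneous components [Ha, BS].

*Step 1: the Cauchy transform.* We can compute $g(w)=\int(w-y)^{-1}d\nu(y)$ by Proposition 4.5. In the semicircular case, $g=\frac1n\operatorname{tr}G$, where $G$ solves (4.3) with $A=A_0$ and $\mathcal S(G)=\sum_jA_jGA_j$ [HRS].

In the group case, put $A_{-j}=A_j^*$. Let $G_j$ be the root block of the resolvent on the branch of the Cayley tree that begins with generator $j\in\{\pm1,\dots,\pm r\}$. Schur complements give
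$$
G_j^{-1}=wI-A_0-\sum_{l\ne-j}A_lG_lA_l^*,\qquad
g=\frac1n\operatorname{tr}\Big(wI-A_0-\sum_lA_lG_lA_l^*\Big)^{-1}.
$$
The first system is a block diagonal instance of (4.3). The final inversion amplifies small errors by $O(t^{-2})$.

*Step 2: mass near the spectrum.* Let $x$ lie in the spectrum, and put $Q(y)=(1-(y-x)^2/4)^k$. Applying the second fact to each entry of $Q(X)$ gives
$$
1\le\|Q(X)\|^2\le n(2k+1)^3\int Q^2d\nu
\le n(2k+1)^3\Big(\nu\big((x-\varepsilon,x+\varepsilon)\big)+e^{-k\varepsilon^2/2}\Big).
$$
Taking $k$ to be a large constant multiple of $\varepsilon^{-2}\log(n/\varepsilon)$, we obtain
$$
\nu\big((x-\varepsilon,x+\varepsilon)\big)\ge\delta:=\frac1{2n(2k+1)^3}. \tag{4.5}
$$
Note that $\delta\le1/n$ and $\log(1/\delta)=O(\log(n/\varepsilon))$.

*Step 3: the distribution function.* We use the standard sinc approximation of the sign function [St],
$$
\phi(u)=\frac{2h}\pi\sum_{|j|\le j_0}\frac{ue^{jh}}{u^2+e^{2jh}}
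=\operatorname{sign}(u)\,\frac h\pi\sum_{|j|\le j_0}\operatorname{sech}(jh-\log|u|).
$$
By Poisson summation, the last sum taken over all integers $j$ equals $(\pi/h)(1+O(e^{-\pi^2/h}))$. For $\varepsilon\le|u|\le3$, truncation changes $\phi(u)$ by $O(e^{-j_0h}/\varepsilon)$. We may thus choose $1/h$ and $j_0h$ of order $\log(n/\varepsilon)$, with $e^h$ rational, so that
$$
|\phi|\le1+\delta/4\ \text{ everywhere},\qquad
|\phi(u)-\operatorname{sign}u|\le\delta/4\ \text{ for }\varepsilon\le|u|\le3 .
$$
The integral $\int\phi(x-y)\,d\nu(y)$ is a linear combination of the numbers $\operatorname{Re}g(x+ie^{jh})$. Hence, for $|x|\le2$, we can compute in polynomial time a number $\hat N(x)$ with
$$
N(x-\varepsilon)-\delta/4\le\hat N(x)\le N(x+\varepsilon)+\delta/4 .
$$

*Step 4: the endpoints.* For $l\in[n]$, put
$$
a_l=\inf\{x:N(x)\ge l/n\},\qquad b_l=\sup\{x:N(x)\le(l-1)/n\}.
$$
These points lie in the support of $\nu$. By the first fact, so does $(b_l,a_l)$. Outside the intervals $[b_l,a_l]$, the function $N$ is locally constant. The spectrum is therefore $\bigcup_l[b_l,a_l]$.

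We claim that $N(a_l-2\varepsilon)\le l/n-\delta$. If $a_l-\varepsilon$ lies in the spectrum, this follows from (4.5). Otherwise $N(a_l-\varepsilon)\le(l-1)/n$ by the first fact.

Consequently, the test $\hat N(x)\ge l/n-\delta/2$ passes for $x\ge a_l+\varepsilon$ and fails for $x\le a_l-3\varepsilon$. Bisection on $[-2,2]$ finds $a_l$ to within $3\varepsilon$. The points $b_l$ are found by applying the same procedure to $-X$. Replacing $\varepsilon$ by $\varepsilon/3$ completes the proof. ∎

## 5. Conclusion

For holomorphic self-maps, a regularized Newton method on the fixed-point residual becomes a polynomial-time algorithm once it is combined with extrapolation of logarithmic order. The analysis uses neither monotonicity nor a convex objective, and it applies in every norm. It gives a randomized polynomial-time solution of the constructive Horn problem and a deterministic polynomial-time computation of the spectra of free operators.

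Several questions remain. Our method does not cover nonsmooth nonexpansive mappings, and its cost is polynomial in $\kappa$ rather than in $\log\kappa$. Lemma 4.4 relies on random flags, so it gives neither a deterministic algorithm for (H) nor a bound for worst-case Brascamp–Lieb data. Finally, the working precision required by our analysis is large. We report no numerical experiments, and an adaptive choice of the order and step size would be needed in practice.

## References

[ABS] N. Avni, J. Breuer and B. Simon, *Periodic Jacobi matrices on trees*, Adv. Math., 370 (2020).

[ACPSY] I. Anagnostides, R. Chauhan, I. Panageas, T. Sandholm and J. Yan, *On the computational complexity of performative prediction*, arXiv:2601.20180, 2026.

[AG] E. L. Allgower and K. Georg, *Introduction to Numerical Continuation Methods*, SIAM, 2003.

[AGLOW] Z. Allen-Zhu, A. Garg, Y. Li, R. Oliveira and A. Wigderson, *Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing*, STOC, 2018.

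[BBvH] A. S. Bandeira, M. T. Boedihardjo and R. van Handel, *Matrix concentration inequalities and free probability*, Invent. Math., 234 (2023).

[BFGOWW] P. Bürgisser, C. Franks, A. Garg, R. Oliveira, M. Walter and A. Wigderson, *Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes*, FOCS, 2019.

[BMS] M. Beecken, J. Mittmann and N. Saxena, *Algebraic independence and blackbox identity testing*, Inform. and Comput., 222 (2013).

[BS] P. Biane and R. Speicher, *Stochastic calculus with respect to free Brownian motion and analysis on Wigner space*, Probab. Theory Related Fields, 112 (1998).

[CDK] R. Chhaibi, T. Daouda and E. Kahn, *Free probability for predicting the performance of feed-forward fully connected neural networks*, NeurIPS, 2022.

[DFZ] C. Daskalakis, G. Farina and B. H. Zhang, *Polynomial-time computation of $\ell_p$-contraction fixed points for even $p$*, arXiv:2607.23863, 2026.

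[EH] C. J. Earle and R. S. Hamilton, *A fixed point theorem for holomorphic mappings*, Proc. Sympos. Pure Math., 16 (1970).

[ESY] K. Etessami, A. Stewart and M. Yannakakis, *A polynomial time algorithm for computing extinction probabilities of multitype branching processes*, SIAM J. Comput., 46 (2017).

[Fe] J. Fearnley, *How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time*, arXiv:2612.02217, 2026.

[Fr] C. Franks, *Operator scaling with specified marginals*, STOC, 2018.

[GGOW] A. Garg, L. Gurvits, R. Oliveira and A. Wigderson, *Algorithmic and optimization aspects of Brascamp–Lieb inequalities, via operator scaling*, Geom. Funct. Anal., 28 (2018).

[Ha] U. Haagerup, *An example of a non nuclear $C^*$-algebra, which has the metric approximation property*, Invent. Math., 50 (1979).

[HLSW] S. Haslebacher, J. Lill, P. Schnider and S. Weber, *Query-efficient fixpoints of $\ell_p$-contractions*, TheoretiCS, 2026; arXiv:2503.16089.

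[Ho] A. Horn, *Eigenvalues of sums of Hermitian matrices*, Pacific J. Math., 12 (1962).

[HRS] J. W. Helton, R. Rashidi Far and R. Speicher, *Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints*, Int. Math. Res. Not., 2007.

[HST] U. Haagerup, H. Schultz and S. Thorbjørnsen, *A random matrix approach to the lack of projections in $C^*_{\rm red}(\mathbb F_2)$*, Adv. Math., 204 (2006).

[Kl] A. A. Klyachko, *Stable bundles, representation theory and Hermitian operators*, Selecta Math., 4 (1998).

[KT] A. Knutson and T. Tao, *The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture*, J. Amer. Math. Soc., 12 (1999).

[Le] F. Lehner, *Computing norms of free operators with matrix coefficients*, Amer. J. Math., 121 (1999).

[MNS] K. D. Mulmuley, H. Narayanan and M. Sohoni, *Geometric complexity theory III: on deciding nonvanishing of a Littlewood–Richardson coefficient*, J. Algebraic Combin., 36 (2012).

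[PV] M. Pimsner and D. Voiculescu, *$K$-groups of reduced crossed products by free groups*, J. Operator Theory, 8 (1982).

[RS] S. Reich and D. Shoikhet, *Nonlinear Semigroups, Fixed Points, and Geometry of Domains in Banach Spaces*, Imperial College Press, 2005.

[St] F. Stenger, *Numerical Methods Based on Sinc and Analytic Functions*, Springer, 1993.

[STW] K. Sikorski, C. W. Tsay and H. Woźniakowski, *An ellipsoid algorithm for the computation of fixed points*, J. Complexity, 9 (1993).

[Ty] D. E. Tyler, *A distribution-free M-estimator of multivariate scatter*, Ann. Statist., 15 (1987).

[vdH] J. van der Hoeven, *Fast evaluation of holonomic functions*, Theoret. Comput. Sci., 210 (1999).

[XLWZ] X. Xiao, Y. Li, Z. Wen and L. Zhang, *A regularized semi-smooth Newton method with projection steps for composite convex programs*, arXiv:1603.07870, 2016.
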